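\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Mean}{\mathbf M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Diameter-free mean value estimates]{Diameter-free mean value estimates for\\
Arkhipov--Chubarikov--Karatsuba systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of solutions of multidimensional Vinogradov systems in a
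finite set $A\subset\R^d$ in terms of its cardinality. For every down-set of
monomials, and every $A$ that does not concentrate on an associated
hypersurface, our exponent tends to the optimal one as the number of variables
grows. For Cartesian products of arbitrary sets we also treat general
translation-dilation invariant systems.

The proofs are variational. We show that an extremizer of a discrete restriction
inequality has little mass in any convex set of small relative volume.
\end{abstract}
\maketitle

\section{Introduction}
The main conjecture in Vinogradov's mean value theorem was proved by Wooley
\cite{W} in degree three and by Bourgain, Demeter, and Guth \cite{BDG} in higher
degrees. Guo and Zhang \cite{GZ} obtained its analogue for Parsell--Vinogradov
systems, and Guo and Zorin-Kranich \cite{GZK} for the systems of Arkhipov,
Chubarikov, and Karatsuba \cite{ACK}. These theorems count solutions in a lattice
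cube. The decoupling proofs rely on curvature rather than arithmetic, so one may
ask whether curvature alone controls the number of solutions in \emph{any} finite
set. For the parabola this question was raised by Bourgain and Demeter \cite{BD}.
We answer it in all dimensions and degrees, in the limit of many variables.

Section~\ref{sec:vol} contains a volume estimate for extremizers, which holds for
any finite family of frequencies. In Section~\ref{sec:ind} we prove the main
theorem by an induction on scales in which the scale of a set is its cardinality.
Section~\ref{sec:gen} deals with systems that are not monomial, and
Section~\ref{sec:low} with sharpness.

\subsection{Notation and statement of the main result}
Let $A$ be a nonempty finite set and $\cP$ a finite-dimensional real vector space
of real functions defined on $A$ or on a larger set. We write $J_s(A;\cP)$ for
the number of solutions in $A^{2s}$ of
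\[
P(x^1)+\dots+P(x^s)=P(y^1)+\dots+P(y^s)\qquad\text{for all }P\in\cP .
\]
For $0<c<1$, we call $A$ \emph{$c$-spread} for $\cP$ if every nonzero $P\in\cP$
has at most $|A|^{1-c}$ zeros in $A$.

A nonempty finite set $\cD\subset\{0,1,\dots\}^d$ is a \emph{down-set} if it is
closed under decreasing coordinates. Let $\cP_\cD$ be the span of the monomials
$x^{\mathbf i}$ with $\mathbf i\in\cD$, and put
\[
\cK_l(\cD):=\sum_{\mathbf i\in\cD}i_l,\qquad \cK(\cD):=\sum_{l=1}^d\cK_l(\cD).
\]
Implicit constants may depend on the system and on parameters such as
$c,\epsilon,s$, but never on the sets in which solutions are counted.

\begin{theorem}\label{thm:main}
For every down-set $\cD$ and all $c,\epsilon\in(0,1)$ there is $s_0$ with the
following property. If $s\ge s_0$ and the finite set $A\subset\R^d$ is $c$-spread
for $\cP_\cD$, then
\begin{equation}\label{eq:main}
J_s(A;\cP_\cD)\lesssim |A|^{2s-\min_l\cK_l(\cD)+\epsilon}.
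\end{equation}
\end{theorem}

No separation, diameter bound, or product structure is assumed. For every $\cD$,
the number $\min_l\cK_l(\cD)$ is the largest for which the statement holds.

\begin{example}\label{ex:PV}
The Parsell--Vinogradov system has $\cD=\{i_1+\dots+i_d\le k\}$ and
$\cK_l=\cK/d=\binom{k+d}{d+1}$. If no hypersurface of degree at most $k$ contains
more than $|A|^{1-c}$ points of $A$, then
$J_s(A;\cP_\cD)\lesssim|A|^{2s-\cK/d+\epsilon}$ for large $s$. Thus, up to the
factor $|A|^\epsilon$, no such set has more solutions than a lattice cube of the
same cardinality. By Cauchy--Schwarz, the $s$-fold sumset of the Veronese image of
$A$ has $\gtrsim|A|^{\cK/d-\epsilon}$ elements.
\end{example}

\begin{example}
The Arkhipov--Chubarikov--Karatsuba system $\cD=\prod_l\{0,\dots,k_l\}$ has
$\cK_l=\frac12k_l(k_1+1)\dotsm(k_d+1)$. The lattice cube is again extremal when
$k_1=\dots=k_d$.
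\end{example}

\subsection{General polynomial systems}
Let $\cP$ be a space of real polynomials on $\R^d$ of degree at most $k$ that
contains $1,x_1,\dots,x_d$. Let $\cW_j(z)$ consist of those $P\in\cP$ whose
derivatives of orders $0,\dots,j-1$ vanish at $z$, and set
\[
\cK(\cP):=\min_{z\in\R^d}\sum_{j=1}^k\dim\cW_j(z).
\]
If $\cP$ is translation-dilation invariant, then $\cK(\cP)$ is the sum of the
degrees in a homogeneous basis, which is called the weight in \cite{PPW}.

\begin{theorem}\label{thm:prod}
For every such $\cP$ and $\epsilon\in(0,1)$ there is $s_0$ such that, for
$s\ge s_0$ and all sets $A_1,\dots,A_d\subset\R$ of cardinality $X$,
\[
J_s(A_1\times\dots\times A_d;\cP)\lesssim X^{2sd-\cK(\cP)+\epsilon}.
\]
\end{theorem}

This is optimal, up to $\epsilon$, for translation-dilation invariant systems with
rational coefficients. There is also a bound with no hypothesis on the set.

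\begin{theorem}\label{thm:hal}
For every such $\cP$ and $\epsilon\in(0,1)$ there is $s_0$ such that, for
$s\ge s_0$ and every nonempty finite $A\subset\R^d$,
\[
J_s(A;\cP)\lesssim|A|^{2s}(Z/|A|)^{\cK(\cP)/d-\epsilon},
\]
where $Z$ is the largest number of zeros in $A$ of a nonzero element of $\cP$.
\end{theorem}

\subsection{Relation to previous works}
For lattice boxes, estimates whose loss in the exponent tends to zero with $s$ go
back to Vinogradov and to \cite{ACK}. Parsell, Prendiville, and Wooley \cite{PPW}
obtained the optimal exponent for translation-dilation invariant systems with
$s_0$ independent of $\epsilon$. The decoupling inequalities in \cite{GZ,GZK}
apply to subsets $A\subset\{1,\dots,N\}^d$, but for large $s$ they give the bound
$N^{2sd-d-\cK+\epsilon}|A|$, which is much weaker than \eqref{eq:main} when $A$ is
sparse.

For the parabola, diameter-free bounds were studied by Mudgal \cite{M}, and the
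essentially sharp one is due to Cushman, Demeter, and Wu; see \cite{CDW} and the
references there. Positively curved hypersurfaces are treated in \cite{LS}.
Lewko \cite{L} studies the one-dimensional Vinogradov system in subsets of finite
fields. Our concern is $d\ge2$ in arbitrary degree, and we make no claim of
priority for $d=1$.

Lemma~\ref{lem:vol} says that an extremizer satisfies a truncated form of Oberlin's
affine curvature condition \cite{O}; see also Gressman \cite{Gre}. Deriving volume
bounds from orders of vanishing is the basic step of the determinant method of
Bombieri and Pila \cite{BP}. The passage from cosines to Gaussian weights is
familiar from the work of Hal\'asz \cite{H}, and Theorem~\ref{thm:hal} can be read
as an inequality of his type that detects curvature. We do not use any decoupling
theorem.

\subsection{Open problems}
In our results $s_0$ depends on $\epsilon$. They therefore fall short of a full
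diameter-free version of \cite{GZ,GZK}, where the exponent is sharp for every $s$.
We expect that $s_0$ can be taken independent of $\epsilon$, and that the bounds
of \cite{GZK} hold for all Cartesian products of sets of equal size. The
limitation of our method is the term $p^{-1/2}$ in \eqref{eq:flag}.

\section{Reduction to a volume estimate}\label{sec:vol}
In this section $\cP$ is a space of dimension $n\ge1$ of real functions on a set
containing the nonempty finite set $D$. We write $e(t)=e^{2\pi it}$ and
$\|P\|_U=\max_U|P|$.

\subsection{Restriction constants}
Let $\Mean$ denote the mean value over $P\in\cP$ of a continuous function of
$(e(P(x)))_{x\in D}$. This is the Haar integral on a compact subgroup of a torus.
It is invariant under translations of $P$ and is unaffected by enlarging $D$. For
nonempty $S\subseteq D$ put
\[
g_S(P):=|S|^{-1}\sum_{x\in S}e(P(x)),\qquad
E_s(S;\cP):=\Mean|g_S|^{2s}=|S|^{-2s}J_s(S;\cP).
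\]
The quantity $E_s$ is nonincreasing in $s$, so it suffices to prove each theorem
for one value of $s$.

Fix $\lambda>0$ and $p\ge\max(2,2\lambda)$, and define $q\in(1,2]$ by
$1/q=1-\lambda/p$. For $w\colon D\to\mathbb C$ let
\[
F_w(P):=\operatorname{Re}\sum_{x\in D}w(x)e(P(x)),\qquad
N(D):=\max_{\|w\|_{\ell^q(D)}=1}\Mean (F_w)_+^p ,
\]
and set $N(\emptyset)=0$. Then $N$ is monotone under inclusion, and
$0<N(D)\le|D|^\lambda$ by H\"older's inequality.

\begin{lemma}\label{lem:comp}
If $p=2s$ is an even integer, then
\[
|D|^\lambda E_s(D;\cP)\lesssim_p N(D)\lesssim_p
(\log 2|D|)^p\max_{\emptyset\ne S\subseteq D}|S|^\lambda E_s(S;\cP).
\]
\end{lemma}
\begin{proof}
For the first bound take $w=e(\theta)|D|^{-1/q}$ and average over $\theta$. For
the second, let $\|w\|_q=1$ and $S_t=\{t/2<|w|\le t\}$ for dyadic
$t\in[1/|D|,1]$. The remaining points contribute at most $1$ to the exponential
sum. If $S_t\neq\emptyset$, then $t\le2|S_t|^{-1/q}$. Expanding the $p$-th power
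shows that the sum over $S_t$ has $p$-th moment at most
$t^pJ_s(S_t;\cP)\le2^p|S_t|^\lambda E_s(S_t;\cP)$. Now apply Minkowski's
inequality.
\end{proof}

\subsection{Extremizers}
Choose $w$ at which the maximum defining $N(D)$ is attained. We call the
probability measure $\mu=|w|^q$ an \emph{extremal measure} of $D$.

\begin{lemma}\label{lem:ext}
Let $U\subseteq D$, and let $\beta,\beta'$ be independent, identically distributed
random elements of $\cP$. If $\E\cos2\pi\beta(x)\ge t>0$ for all $x\in U$, then
\[
t^p\mu(U)^\lambda N(D)\le\omega N(U),\qquad\text{where}\quad
\omega:=\E\Bigl(\int\cos^2\pi(\beta-\beta')\,d\mu\Bigr)^{p/2}.
\]
\end{lemma}
\begin{proof}
Write $F=(F_w)_+$ and $N=N(D)$. For every $\varphi\colon D\to\mathbb C$,
\begin{equation}\label{eq:max}
\Mean(F_{\varphi w})_+^p\le N\|\varphi\|_{L^q(\mu)}^p,
\end{equation}
with equality at $\varphi=1$. Differentiating at $\varphi=1$ gives
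\begin{equation}\label{eq:EL}
\Mean[F^{p-1}F_{\psi w}]=N\int\operatorname{Re}\psi\,d\mu
\qquad\text{for all }\psi\colon D\to\mathbb C.
\end{equation}
For $b\in\cP$ and $\varphi=(1+e(b))/2$, the arithmetic-geometric mean inequality
gives $F(P)F(P+b)\le(F_{\varphi w}(P))_+^2$. Since $q\le2$, it follows from
\eqref{eq:max} that
\begin{equation}\label{eq:overlap}
\Mean[F^{p/2}F(\cdot+b)^{p/2}]\le N\Bigl(\int\cos^2\pi b\,d\mu\Bigr)^{p/2}.
\end{equation}

Let $G(P)=\E F(P+\beta)^{p-1}$. By translation invariance and \eqref{eq:EL} with
$\psi=1_Ue(-\beta)$,
\[
\Mean[G\,F_{1_Uw}]\ge Nt\mu(U).
\]
H\"older's inequality in $\beta$ gives
\[
G^{p/(p-1)}\le\bigl(\E F(\cdot+\beta)^p\bigr)^{\frac{p-2}{p-1}}
\bigl(\E F(\cdot+\beta)^{p/2}\bigr)^{\frac2{p-1}}.
\]
By H\"older's inequality for $\Mean$ and \eqref{eq:overlap} with
$b=\beta-\beta'$, we get $\Mean G^{p/(p-1)}\le N\omega^{1/(p-1)}$. Finally,
$\Mean(F_{1_Uw})_+^p\le N(U)\mu(U)^{p-\lambda}$. Since $G\ge0$, these estimates
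combine to give
\[
Nt\mu(U)\le N^{1-1/p}\omega^{1/p}N(U)^{1/p}\mu(U)^{1-\lambda/p}.\qedhere
\]
\end{proof}

Taking $\beta=0$ we obtain
\begin{equation}\label{eq:triv}
\mu(U)^\lambda N(D)\le N(U)\le|U|^\lambda .
\end{equation}

\subsection{The volume estimate}
Put $\rho:=1/(2n+2)$.

\begin{lemma}\label{lem:vol}
There is $U_0\subseteq D$ with $\mu(U_0)\ge\rho$ such that either a nonzero
$P\in\cP$ vanishes on $U_0$, or both of the following statements hold.
\begin{enumerate}
\item Let $\emptyset\neq U\subseteq U_0$, $0<\delta\le1\le L$, and let
$\cP\supseteq\cW_1\supseteq\dots\supseteq\cW_k$ be subspaces such that
$\|P\|_U\le L\delta^j\|P\|_{U_0}$ for $P\in\cW_j$. Then
\begin{equation}\label{eq:flag}
\mu(U)^\lambda N(D)\le C_n\bigl(L^n\delta^{\sum_j\dim\cW_j}+p^{-1/2}\bigr)N(U).
\end{equation}
\item For nonzero $P\in\cP$ and $0<\tau\le1$,
\begin{equation}\label{eq:sub}
\mu\{x\in U_0:|P(x)|\le\tau\|P\|_{U_0}\}^\lambda\le C_n(\tau+p^{-1/2}).
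\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Implicit constants in this proof depend only on $n$. Let
$B(U)=\{P:\|P\|_U\le1\}$ and $V(U)=1/\vol B(U)$. Choose $U_0$ to minimize $V$ among
subsets of measure at least $\rho$. If $V(U_0)=0$, then a nonzero $P$ vanishes on
$U_0$. Otherwise we claim that
\begin{equation}\label{eq:V}
\mu(U)^\lambda N(D)\lesssim\bigl(V(U)/V(U_0)+p^{-1/2}\bigr)N(U).
\end{equation}

Take any centered ellipsoid contained in $B(U)$, and give $\cP$ the Euclidean
structure and volume for which it is the unit ball. By John's theorem, it suffices
to prove \eqref{eq:V} with $1$ in place of $V(U)$ for every such ellipsoid. The
evaluation functionals $\xi(x)\colon P\mapsto P(x)$ have norm at most $1$ for
$x\in U$. Let $\sqrt p\,\beta$ be a standard Gaussian vector in $\cP$.
Lemma~\ref{lem:ext} applies with $t^p=e^{-2\pi^2}$, so we must show that
$\omega\lesssim1/V(U_0)+p^{-1/2}$.

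For $\mathbf x=(x^1,\dots,x^n)\in D^n$ let
\[
R(\mathbf x)=\Bigl\{x\in D:\xi(x)\in\sum_{i=1}^n[-1,1]\,\xi(x^i)\Bigr\}.
\]
Among any $n+1$ vectors in $\R^n$, one is a combination of the others with
coefficients in $[-1,1]$. By symmetry, $\int\mu(R(\mathbf x))\,d\mu^n\ge2\rho$.
Hence the set $\Omega=\{\mathbf x:\mu(R(\mathbf x))\ge\rho\}$ has
$\mu^n(\Omega)\ge\rho$. The body $B(R(\mathbf x))$ contains
$\{P:\sum_i|P(x^i)|\le1\}$. Therefore
\begin{equation}\label{eq:det}
|\det(\xi(x^1),\dots,\xi(x^n))|\gtrsim V(R(\mathbf x))\ge V(U_0)
\qquad(\mathbf x\in\Omega).
\end{equation}
Put $b=\beta-\beta'$, and let $\E_\Omega$ be the average with respect to $\mu^n$
conditioned on $\Omega$. By $1-u\le e^{-u}$ and Jensen's inequality,
\begin{equation}\label{eq:jen}
\Bigl(\int\cos^2\pi b\,d\mu\Bigr)^{p/2}
\le\E_\Omega\prod_{i=1}^n\exp\Bigl(-\frac{\rho p}{2n}\sin^2\pi b(x^i)\Bigr).
\end{equation}

Fix $\mathbf x\in\Omega$, and let $\sigma_i$ be the distance from $\xi(x^i)$ to the
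span of the preceding vectors. Given $b(x^1),\dots,b(x^{i-1})$, the variable
$b(x^i)$ is Gaussian with variance $2\sigma_i^2/p$. Its density modulo $1$ is
$O(1+\sqrt p/\sigma_i)$, and the integral of the $i$-th factor in \eqref{eq:jen}
over a period is $O(p^{-1/2})$. So the conditional expectation of that factor is
at most $\min(1,O(1/\sigma_i+p^{-1/2}))$. The product of these bounds is
$O(p^{-1/2})$ if some $\sigma_i\ge\sqrt p$, and $O(1/\prod_i\sigma_i)$ otherwise.
Since $\prod_i\sigma_i$ is the left-hand side of \eqref{eq:det}, this proves
\eqref{eq:V}.

For (1), choose a Euclidean norm comparable to $\|\cdot\|_{U_0}$ and an orthonormal
basis $(P_i)$ adapted to the flag. Let $j(i)$ be the largest $j$ with
$P_i\in\cW_j$, where $\cW_0=\cP$. The convex set $B(U)$ contains the vectors
$\pm L^{-1}\delta^{-j(i)}P_i$, and $\sum_ij(i)=\sum_{j\ge1}\dim\cW_j$. Thus
\eqref{eq:V} implies \eqref{eq:flag}. Statement (2) is the case $k=L=1$,
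$\cW_1=\R P$, $\delta=\tau$, because $N(U)\le N(D)$.
\end{proof}

\section{Induction on scales}\label{sec:ind}
Small pieces of a spread set may lie on hypersurfaces. We therefore work in a class
of systems that is closed both under restriction to a subset and under passage to
the functions vanishing on it.

\subsection{Ladders}
Fix $d,k\ge1$.

\begin{definition}
A \emph{ladder} on a finite set $A\subset\R^d$ is a space $\cP$ of real functions
on $A$ together with subspaces
\[
\cP=\cP_{l,0}\supseteq\cP_{l,1}\supseteq\dots\supseteq\cP_{l,k}\qquad(1\le l\le d)
\]
such that $x_l\cP_{l,j}\subseteq\cP_{l,j-1}$ for $1\le j\le k$. Its \emph{weights}
are $\kappa_l:=\sum_{j=1}^k\dim\cP_{l,j}\le k\dim\cP$.
\end{definition}

For $B\subseteq A$, the spaces $\{P\in\cP_{l,j}:P|_B=0\}$ form a ladder $\cP'$ on
$A$, and the restrictions $\cP_{l,j}|_B$ form a ladder $\cP''$ on $B$. Their
weights satisfy
\begin{equation}\label{eq:add}
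\kappa_l'+\kappa_l''=\kappa_l .
\end{equation}

\subsection{One step of the iteration}

\begin{lemma}\label{lem:step}
Let $n\ge1$, $0<\epsilon<1$, and $\lambda\ge2(kn)^2/\epsilon$. There are a power of
two $M$ and a number $p_0$ such that the following holds for $p\ge p_0$. Let $\cP$
be a ladder of dimension $n$ on $A$. Let $D\subseteq A$ be the union of sets
$D_1,\dots,D_M$ whose projections to the $l$-th axis have disjoint convex hulls. If
every nonzero $P\in\cP$ has at most $Z$ zeros in $D$, then
\[
N(D)\le\max\Bigl((Z/\rho)^\lambda,\;M^{\lambda-\kappa_l+\epsilon}\max_iN(D_i)\Bigr).
\]
\end{lemma}
\begin{proof}
Write $\kappa=\kappa_l$, so that $\kappa/\lambda\le1/2$ and
$\kappa^2/\lambda\le\epsilon/2$. Assume $D\ne\emptyset$, and take $\mu$ and $U_0$
from Lemma~\ref{lem:vol}. If a nonzero $P$ vanishes on $U_0$, or if
$\mu(D_i)\ge M^{-1+\kappa/\lambda}$ for some $i$, then the claim follows from
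\eqref{eq:triv}. Assume that neither happens.

Call a set $D_i\cap U_0$ \emph{heavy} if it has measure at least $\rho/(4M)$. The
other sets have total measure at most $\rho/4$. Among the heavy sets choose $U$
whose projection to the $l$-th axis has the least diameter, say $h$, and let $z$ be
a point of that projection. Let $r\ge0$ be a median of $|x_l-z|$ on $U_0$. Then both
\[
\{x\in U_0:|x_l-z|\le r\}\quad\text{and}\quad\{x\in U_0:|x_l-z|\ge r\}
\]
have measure at least $\rho/2$. The first meets at least
$\frac\rho4M^{1-\kappa/\lambda}$ heavy sets, and all but at most two of these
project into $[z-r,z+r]$. For large $M$ it follows that $r>0$ and
\[
h\le\delta r,\qquad\text{where }\delta:=16\rho^{-1}M^{-1+\kappa/\lambda}\le1.
\]

By \eqref{eq:sub} there is $\tau=\tau(n,\lambda)\in(0,1]$ such that, for large $p$
and every $Q\in\cP$, the second set contains a point at which
$|Q|\ge\tau\|Q\|_{U_0}$. Hence
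\[
\|(x_l-z)^jQ\|_{U_0}\ge\tau r^j\|Q\|_{U_0},\qquad
\|(x_l-z)^jQ\|_U\le h^j\|Q\|_{U_0}.
\]
The spaces $\cW_j=(x_l-z)^j\cP_{l,j}$ are nested subspaces of $\cP$, and
$\dim\cW_j=\dim\cP_{l,j}$ by the first inequality. Thus \eqref{eq:flag} applies
with $L=1/\tau$. If also $p\ge M^{2kn}$, it gives
\[
N(D)\le C\,M^{\lambda-\kappa+\epsilon/2}N(U)
\]
with $C=C(n,k,\lambda)$. It remains to choose $M$ with $M^{\epsilon/2}\ge C$.
\end{proof}

\subsection{Trees}
A finite set $T\subset\R^d$ is a \emph{tree} of type $(X_1,\dots,X_d)$ if the $X_l$
are powers of two, possibly $1$, and each value of $(x_1,\dots,x_{l-1})$ that occurs
in $T$ is followed by exactly $X_l$ values of $x_l$. Every finite set $S$ is a
disjoint union of at most $(\log_22|S|)^d$ trees. To see this, split each fiber in
the last coordinate according to the binary expansion of its cardinality, group the
parts of equal size, and use induction on $d$.

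Given a ladder of dimension at most $n$, put $W(T):=\prod_lX_l^{\kappa_l}$. For
trees $T\subseteq I$, the type of $T$ is coordinatewise at most that of $I$, so
\begin{equation}\label{eq:W}
W(I)\le|I|^{kn},\qquad W(T)\ge(|T|/|I|)^{kn}W(I).
\end{equation}

\begin{proposition}\label{prop}
For all $n\ge1$ and $c,\epsilon\in(0,1)$ there is $s$ such that
\[
E_s(A;\cP)\lesssim|A|^\epsilon/W(A)
\]
whenever $\cP$ is a ladder of dimension at most $n$ on a tree $A$ that is $c$-spread
for $\cP$. The implicit constant and $s$ depend only on $d,k,n,c,\epsilon$.
\end{proposition}

\begin{lemma}\label{lem:sets}
Suppose that Proposition~\ref{prop} holds for some $n$ and all $c,\epsilon$. Then for
all $c,\epsilon\in(0,1)$ there is $s$ such that, for every ladder $\cP$ of dimension
at most $n$ on a $c$-spread set $S$,
\[
E_s(S;\cP)\lesssim|S|^{-kn}+|S|^\epsilon\max_T1/W(T).
\]
The maximum is over trees $T\subseteq S$ with $|T|\ge|S|^{1-\epsilon}$, and is zero if
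there are none.
\end{lemma}
\begin{proof}
We may assume $\epsilon\le c/2$ and $|S|>1$. Split $S$ into trees. Those with
$|T|\ge|S|^{1-\epsilon}$ are $c/2$-spread for $\cP$, so restriction to them is
injective and preserves the weights. The other trees contribute
$O(|S|^{-\epsilon/2})$ to $g_S$. Apply Minkowski's inequality, with $s\ge kn/\epsilon$.
\end{proof}

We prove Proposition~\ref{prop} by induction on $n$. Let $n=1$. The claim is trivial
unless $\kappa_l>0$ and $X_l>1$ for some $l$. In that case a nonzero $P\in\cP$
satisfies $x_lP=\gamma P$ with a constant $\gamma$, so it vanishes on at least half
of $A$. Then $|A|\le2^{1/c}$, and the claim is again trivial.

From now on let $\dim\cP=n\ge2$ and $X:=|A|\ge2$. Set
\[
\sigma:=\min(c,\epsilon),\qquad\lambda:=2(kn)^2/\sigma,
\]
take $M$ from Lemma~\ref{lem:step}, and let $p=2s$ with $s$ even and sufficiently
large. We will show that $E_s(A;\cP)\lesssim X^{C\epsilon}/W(A)$. Here and below, a
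constant $C$ in an exponent depends only on $k$ and $n$, so this suffices.

\subsection{A stopping time decomposition}
We define nested \emph{cells}, starting from $A$. A cell with more than one point is a
tree of type $(1,\dots,1,Y,X_{l+1},\dots,X_d)$ with $Y>1$. Its children are obtained by
dividing the $Y$ values of $x_l$ into $\min(M,Y)$ equal runs of consecutive values.
All cells of one generation have the same type.

Let $A^*$ be $A$ with the common zeros of $\cP$ removed, so that
$|A\setminus A^*|\le X^{1-c}$. Call a nonempty set $B\subseteq A^*$ \emph{flat} if a
nonzero $P\in\cP$ vanishes on $B$, and $B$ lies in a cell with at most $X^\sigma|B|$
points. Singletons are flat because $n\ge2$. Partition $A^*$ by repeatedly removing a
flat subset of the largest possible size. For each power of two $m\le X$, let $D^m$ be
the union of the removed sets with cardinality in $[m,2m)$. By maximality, $D^m$
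contains no flat set with $2m$ or more points. Minkowski's inequality and
Lemma~\ref{lem:comp} give
\begin{equation}\label{eq:first}
E_s(A;\cP)\lesssim X^{-2cs}+X^\epsilon\max_mX^{-\lambda}N(D^m).
\end{equation}

Fix $m$ and write $D=D^m$. The \emph{final} cells are those of the last generation
whose cells have at least $\min(X,2mX^\sigma)$ points. If $I$ is a final cell or an
ancestor of one, then
\begin{equation}\label{eq:zeros}
\text{every nonzero $P\in\cP$ has at most $X^{-\sigma}|I|$ zeros in $D\cap I$.}
\end{equation}
For $I=A$ this holds because $A$ is $c$-spread. For the other cells
$|I|\ge2mX^\sigma$, so a larger set of zeros would be a flat subset of $D$ with more
than $2m$ points.

Put $b(I):=W(I)|I|^{-\lambda}N(D\cap I)$. If a proper ancestor $I$ of a final cell has
$M$ children $I'$, then Lemma~\ref{lem:step}, \eqref{eq:zeros}, and
$W(I)\le X^{kn}\le X^{\sigma\lambda}$ give
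\[
b(I)\le\max\bigl(\rho^{-\lambda},\,M^\epsilon\max_{I'}b(I')\bigr).
\]
If it has fewer children, then $b(I)\le M^{kn}\max_{I'}b(I')$, by \eqref{eq:triv}
applied to the child of largest extremal measure. This second case occurs in at most
$d$ generations. Consequently
\begin{equation}\label{eq:chain}
b(A)\lesssim X^\epsilon\Bigl(1+\max_{I\text{ final}}b(I)\Bigr).
\end{equation}

\subsection{Dimensional reduction}
Let $I$ be a final cell. We claim that $b(I)\lesssim X^{C\epsilon}$. By
Lemma~\ref{lem:comp}, it suffices to show that
\begin{equation}\label{eq:goal}
W(I)(|S|/|I|)^\lambda E_s(S;\cP)\lesssim X^{C\epsilon}
\qquad(\emptyset\ne S\subseteq D\cap I).
\end{equation}
This is clear if $|S|\le X^{-\sigma/2}|I|$, since $\sigma\lambda/2\ge kn$. Otherwise
$S$ is $\sigma/2$-spread by \eqref{eq:zeros}. In particular, restriction to $S$ is
injective, and we regard $\cP$ as a ladder on $S$.

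Each of the removed sets that make up $D$ lies in a single final cell, and
$|I|\le2MmX^\sigma$. Hence $S$ is a disjoint union of at most $2MX^\sigma$ sets $H$, on
each of which some nonzero element of $\cP$ vanishes.

Any nonempty $H'\subseteq A$ has a subset $B$ with $|B|\ge X^{-n\sigma}|H'|$ that is
$\sigma$-spread for $\cP|_B$. Indeed, start with $B=H'$. Whenever a nonzero element of
$\cP|_B$ has more than $X^{-\sigma}|B|$ zeros, replace $B$ by this set of zeros. Each
replacement lowers $\dim\cP|_B$, so there are at most $n$ of them.

From each $H$ we remove such subsets $B$ for as long as more than $X^{-2\sigma}|S|$
points remain. This covers all but $2MX^{-\sigma}|S|$ points of $S$ by disjoint sets
with $|B|\ge X^{-(n+3)\sigma}|I|$. Convexity gives
\begin{equation}\label{eq:mixed}
E_s(S;\cP)=\Mean\bigl[|g_S|^s|g_S|^s\bigr]
\lesssim X^{-\sigma s}+\max_B\Mean\bigl[|g_B|^s|g_S|^s\bigr].
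\end{equation}

Fix $B$, and let $\cP'$ on $S$ and $\cP''$ on $B$ be the ladders in \eqref{eq:add}.
Both are nonzero, since $B\subseteq H$ and $B\subseteq A^*$. So both have dimension
less than $n$. The last mean in \eqref{eq:mixed} is the probability that $s$ random
points of $B$ and $s$ random points of $S$, half of each on either side, solve the
system. The equations from $\cP'$ involve only the latter $s$ points. Once these are
fixed, the points of $B$ must solve an inhomogeneous system for $\cP''$, which by
Cauchy--Schwarz has no more solutions than the homogeneous one. Thus
\[
\Mean\bigl[|g_B|^s|g_S|^s\bigr]\le E_{s/2}(S;\cP')\,E_{s/2}(B;\cP'').
\]
By the inductive hypothesis, Lemma~\ref{lem:sets} applies to both factors. The sets $S$
and $B$, and the trees that occur in that lemma, are subsets of $I$ with at least
$X^{-C\epsilon}|I|$ points. By \eqref{eq:W}, the two factors are therefore
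$\lesssim X^{C\epsilon}/W'(I)$ and $\lesssim X^{C\epsilon}/W''(I)$, where $W'$ and $W''$
are formed with the weights of $\cP'$ and $\cP''$. We have $W'(I)W''(I)=W(I)$ by
\eqref{eq:add}. This proves \eqref{eq:goal} once $\sigma s\ge kn$.

Together with \eqref{eq:first} and \eqref{eq:chain}, this completes the proof of
Proposition~\ref{prop}.\qed

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}
We may assume $|A|>1$, so that restriction to $A$ is injective on $\cP_\cD$. Let $k\ge1$
bound the degrees of the monomials. Let $\cP_{l,j}$ be spanned by those $x^{\mathbf i}$
for which $x_l^jx^{\mathbf i}\in\cP_\cD$. Since $\cD$ is a down-set, this is a ladder, and
\[
\kappa_l=\sum_{j\ge1}|\{\mathbf i\in\cD:i_l\ge j\}|=\cK_l(\cD).
\]
Every tree satisfies $W(T)\ge|T|^{\min_l\kappa_l}$. The theorem now follows from
Lemma~\ref{lem:sets}, applied with a smaller $\epsilon$.\qed

\section{General systems}\label{sec:gen}
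In this section $\cP$ is a space of polynomials of degree at most $k$ containing
$1,x_1,\dots,x_d$. We write $n=\dim\cP$ and $\cK=\cK(\cP)$, and note that $\cK\ge d$.

\subsection{Proof of Theorem~\ref{thm:prod}}
Set $\lambda=2\cK^2/\epsilon$. We will choose powers of two $M_0\le M$ and then $p=2s$,
in this order. By Lemma~\ref{lem:comp} it suffices to show that
\begin{equation}\label{eq:prodgoal}
N(A)\lesssim X^{d\lambda-\cK+\epsilon},\qquad A=A_1\times\dots\times A_d .
\end{equation}
By monotonicity we may assume that $X$ is a power of two. We use induction on $X$, the
case $X<M$ being trivial. For $m\in\{M_0,M\}$, divide each $A_l$ into $m$ equal runs of
consecutive elements, and call a product of runs an \emph{$m$-block}. The induction
closes if some $m$-block $Q$ satisfies
\begin{equation}\label{eq:block}
N(A)\le m^{d\lambda-\cK+\epsilon}N(Q).
\end{equation}

Apply Lemma~\ref{lem:vol} to $D=A$. If a nonzero $P$ vanishes on $U_0$, then
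$|U_0|\le kX^{d-1}$ by the Schwartz--Zippel lemma, and \eqref{eq:prodgoal} follows from
\eqref{eq:triv}. If some $m$-block has measure at least $m^{-d+\cK/\lambda}$, then
\eqref{eq:triv} gives \eqref{eq:block}. Assume that neither happens. Call an $m$-block
\emph{heavy} if $\mu(Q\cap U_0)\ge\frac\rho2m^{-d}$. The heavy blocks have total measure
at least $\rho/2$, so there are at least $\frac\rho2m^{d-\cK/\lambda}$ of them.

Let $R$ be the smallest axis-parallel box containing $U_0$. Its side lengths $r_l$ are
positive, since $\cP$ contains the affine functions. We claim that
\begin{equation}\label{eq:norming}
\sup_R|P|\le L\|P\|_{U_0}\qquad(P\in\cP),
\end{equation}
with $L$ independent of $M$ and $p$. For a heavy $M_0$-block $Q$, let $R_Q$ be the
smallest axis-parallel box containing $Q\cap U_0$. Apply \eqref{eq:sub} to $x_l-z_l$
with $z\in Q\cap U_0$, and note that $\|x_l-z_l\|_{U_0}\ge r_l/2$. For large $p$ this
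shows that the $l$-th side of $R_Q$ has length at least $\tau r_l$, where
$\tau=\tau(d,n,\lambda,M_0)>0$.

The boxes $R_Q$ lie in distinct cells of an arrangement of fewer than $dM_0$
hyperplanes. A real algebraic hypersurface of degree at most $2k$ meets
$O_{d,k}(M_0^{d-1})$ cells of such an arrangement \cite{BPR}. There are at least
$\frac\rho2M_0^{d-1/2}$ heavy blocks. So we can fix $M_0$ such that, for every nonzero
$P$, some $R_Q$ misses the set $\{P^2=4\|P\|_{U_0}^2\}$. This box is connected and meets
$U_0$, so $|P|\le2\|P\|_{U_0}$ on it. Equivalence of norms on polynomials of degree at
most $k$ now gives \eqref{eq:norming}.

Let $\delta=2d\rho^{-1}M^{-1+\cK/\lambda}$, which is at most $1$ for large $M$. Fewer
than $1/\delta$ of the $M$ runs in $A_l$ meet the $l$-th side of $R$ in a set of diameter
greater than $\delta r_l$. Hence fewer than $\frac\rho2M^{d-\cK/\lambda}$ of the
$M$-blocks have such a run as a factor. Choose a heavy $M$-block $Q$ with no such factor,
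and let $U=Q\cap U_0$ and $z\in U$. Rescale $R$ to the unit cube. Taylor's formula and
\eqref{eq:norming} give
\[
\|P\|_U\lesssim_{d,k}L\delta^j\|P\|_{U_0}\qquad(P\in\cW_j(z)).
\]
For $p\ge M^{2\cK}$, the estimate \eqref{eq:flag} yields
$N(A)\le CM^{d\lambda-\cK+\epsilon/2}N(Q)$ with $C$ independent of $M$ and $p$. This
implies \eqref{eq:block} when $M$ is large.\qed

\subsection{Proof of Theorem~\ref{thm:hal}}
We use the Yomdin--Gromov lemma \cite{Gro,PW} in the following form. A nonempty
semialgebraic set $Y\subset(-1,1)^n$ of dimension at most $d$ is the union of the images
of $O(1)$ maps $\varphi\colon(0,1)^d\to Y$ with $\|\varphi\|_{C^k}\le1$. The number of
maps depends only on $n$, $k$, and the number and degrees of the polynomials defining $Y$.

Set $\lambda=\cK/d-\epsilon>0$ and $p=2s$, and apply Lemma~\ref{lem:vol} to $D=A$. If a
nonzero $P$ vanishes on $U_0$, then $N(A)\le(Z/\rho)^\lambda$ by \eqref{eq:triv}, and
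Lemma~\ref{lem:comp} gives the theorem. We show that the other alternative is impossible
for large $p$.

In that alternative $\|\cdot\|_{U_0}$ is a norm. By John's theorem there is a basis
$\Phi=(P_1,\dots,P_n)$ of $\cP$ with $\|P_i\|_{U_0}\le1/2$ and
$|\alpha|\lesssim\|\alpha\cdot\Phi\|_{U_0}$ for $\alpha\in\R^n$. Parametrize
$Y=\Phi(\R^d)\cap(-1,1)^n$ as above. Since $x_1,\dots,x_d\in\cP$, each map has the form
$\varphi=\Phi\circ\psi$ with $\psi$ of class $C^k$.

Divide $(0,1)^d$ into cubes of side $\delta$, where $1/\delta$ is an integer. For some
map and some cube $\theta$, the set $U=U_0\cap\psi(\theta)$ has $\mu(U)\gtrsim\delta^d$.
Let $z$ be the image under $\psi$ of the center of $\theta$. For
$P=\alpha\cdot\Phi\in\cW_j(z)$, the function $P\circ\psi=\alpha\cdot\varphi$ vanishes to
order $j$ at that center. Hence $\|P\|_U\lesssim\delta^j\|P\|_{U_0}$. By \eqref{eq:flag}
and $N(U)\le N(A)$,
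\[
\delta^{\cK-d\epsilon}\lesssim\delta^{\cK}+p^{-1/2},
\]
with a constant independent of $\delta$, $p$, and $A$. This is false if $\delta$ is small
and $p\ge\delta^{-2\cK}$.\qed

\section{Lower bounds}\label{sec:low}
Let $A=\prod_l\{1,\dots,X_l\}$. Sums of $s$ vectors $(x^{\mathbf i})_{\mathbf i\in\cD}$
with $x\in A$ take $O(\prod_lX_l^{\cK_l})$ values. By Cauchy--Schwarz,
\[
J_s(A;\cP_\cD)\gtrsim|A|^{2s}\prod_lX_l^{-\cK_l}.
\]
A nonzero polynomial of degree at most $k$ has at most $k|A|/\min_lX_l$ zeros in $A$.

Fix $0<\gamma<1$. Take $X_l=X$ for one index minimizing $\cK_l$, and
$X_l=\lceil X^\gamma\rceil$ for the others. For large $X$, the set $A$ is
$\gamma/(2d)$-spread and
\[
J_s(A;\cP_\cD)\gtrsim|A|^{2s-\min_l\cK_l-\gamma\cK}.
\]
So $\min_l\cK_l$ cannot be increased in Theorem~\ref{thm:main}. If the $\cK_l$ are all
equal, then cubes show this for each fixed $c<1/d$. The same count, applied to a
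homogeneous basis with integer coefficients, proves the optimality of
Theorem~\ref{thm:prod} for rational translation-dilation invariant systems.

Finally, a power saving in the non-concentration hypothesis is needed. In
Example~\ref{ex:PV}, suppose that $A$ contains an arithmetic progression of length
$|A|^{1-o(1)}$. Counting solutions within the progression gives
\[
J_s(A;\cP_\cD)\ge|A|^{2s-k(k+1)/2-o(1)},
\]
and $k(k+1)/2<\binom{k+d}{d+1}$ whenever $d,k\ge2$.

\begin{thebibliography}{GZK20}
\bibitem[ACK04]{ACK} G.~I. Arkhipov, V.~N. Chubarikov, and A.~A. Karatsuba,
\emph{Trigonometric sums in number theory and analysis}, de Gruyter, 2004.
\bibitem[BPR96]{BPR} S.~Basu, R.~Pollack, and M.-F. Roy, On the number of cells defined
by a family of polynomials on a variety, \emph{Mathematika} 43 (1996).
\bibitem[BP89]{BP} E.~Bombieri and J.~Pila, The number of integral points on arcs and
ovals, \emph{Duke Math. J.} 59 (1989).
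\bibitem[BD15]{BD} J.~Bourgain and C.~Demeter, The proof of the $l^2$ decoupling
conjecture, \emph{Ann. of Math.} 182 (2015).
\bibitem[BDG16]{BDG} J.~Bourgain, C.~Demeter, and L.~Guth, Proof of the main conjecture
in Vinogradov's mean value theorem for degrees higher than three, \emph{Ann. of Math.}
184 (2016).
\bibitem[CDW26]{CDW} A.~Cushman, C.~Demeter, and S.~Wu, Diameter-free reverse
inequalities and superorthogonality, arXiv:2609.13105.
\bibitem[Gre19]{Gre} P.~T. Gressman, On the Oberlin affine curvature condition,
\emph{Duke Math. J.} 168 (2019).
\bibitem[Gro87]{Gro} M.~Gromov, Entropy, homology and semialgebraic geometry,
\emph{Ast\'erisque} 145--146 (1987).
\bibitem[GZ19]{GZ} S.~Guo and R.~Zhang, On integer solutions of Parsell--Vinogradov
systems, \emph{Invent. Math.} 218 (2019).
\bibitem[GZK20]{GZK} S.~Guo and P.~Zorin-Kranich, Decoupling for moment manifolds
associated to Arkhipov--Chubarikov--Karatsuba systems, \emph{Adv. Math.} 360 (2020).
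\bibitem[Hal77]{H} G.~Hal\'asz, Estimates for the concentration function of
combinatorial number theory and probability, \emph{Period. Math. Hungar.} 8 (1977).
\bibitem[Lew26]{L} M.~Lewko, The Vinogradov system in finite fields and two-source
extractors with arbitrarily small min-entropy rate, arXiv:2611.34837.
\bibitem[Los26]{LS} \emph{Lossless subcritical decoupling for positively curved
hypersurfaces}, preprint, arXiv:2612.48329.
\bibitem[Mud23]{M} A.~Mudgal, Diameter-free estimates for the quadratic Vinogradov mean
value theorem, \emph{Proc. Lond. Math. Soc.} 126 (2023).
\bibitem[Obe03]{O} D.~M. Oberlin, Affine dimension: measuring the vestiges of curvature,
\emph{Michigan Math. J.} 51 (2003).
\bibitem[PPW13]{PPW} S.~T. Parsell, S.~M. Prendiville, and T.~D. Wooley, Near-optimal
mean value estimates for multidimensional Weyl sums, \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem[PW06]{PW} J.~Pila and A.~J. Wilkie, The rational points of a definable set,
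\emph{Duke Math. J.} 133 (2006).
\bibitem[Woo16]{W} T.~D. Wooley, The cubic case of the main conjecture in Vinogradov's
mean value theorem, \emph{Adv. Math.} 294 (2016).
\end{thebibliography}
\end{document}
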